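\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{Res}{Theorem}
\newtheorem{CorRes}{Corollary}
\newtheorem{Lemme}{Lemma}[section]
\newtheorem{Thm}[Lemme]{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Lemme]{Definition}
\newtheorem{Rem}[Lemme]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathbb O}
\newcommand{\F}{\mathbb F}
\newcommand{\Per}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
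\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{The isoperimetric profile of the complex, quaternionic and octonionic projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\sc abstract}. We solve the isoperimetric problem in $\CC P^2$, $\HH P^2$ and $\OO P^2$. The isoperimetric regions are exactly the geodesic balls of at most half of the total volume, and their complements. The proof rests on a second result, valid in every dimension: the embedded minimal hypersurfaces of index one of $\CC P^n$, $\HH P^n$ and $\OO P^2$ are the minimal tubes around projective subspaces. This determines the width of these spaces. The width then serves as the boundary value for a sharp differential inequality satisfied by the mountain pass level of perimeter minus $h$ times volume. For $n\geq3$ the same argument shows that, up to half of the volume, the profile is at least $\sqrt{e/\pi}>0.93$ times that of geodesic balls.
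\bigskip

\centerline{{\bf AMS subject classification:} 49Q20, 53A10, 53C35, 53C42, 58E12.}

\tableofcontents

\section{Introduction}\label{Sec:Intro}

Throughout, $\F$ is one of the algebras $\CC,\HH,\OO$, and $M=\F P^n$ is the projective space over $\F$, with $n\geq2$, and $n=2$ if $\F=\OO$. It carries the symmetric metric with sectional curvatures in $[1,4]$. We put
\[
d=\dim_\R\F,\qquad \delta=d-1,\qquad D=d(n-1),\qquad m=\delta+D=\dim M-1 .
\]
The manifold $M$ is simply connected, has diameter $\pi/2$, and is Einstein with constant $D+4\delta$. The letters $V$, $A$ and $\Per$ stand for volume, $m$-dimensional Hausdorff measure and perimeter. Sets that differ by a null set are identified. Mean curvature is the sum of the principal curvatures, and it is positive on the boundary of small balls.

\subsection{The isoperimetric profile}

\begin{Def}
The \textbf{isoperimetric profile} of $M$ is
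\[
I_M(v)=\inf\{\Per(\Omega):\ \Omega\subset M,\ V(\Omega)=v\},\qquad v\in\,]0,V(M)[ .
\]
A set attaining the infimum is an \textbf{isoperimetric region}. We write $I_B(v)$ for the perimeter of a geodesic ball of $M$ of volume $v$.
\end{Def}

The hypersurfaces produced by variational methods may be singular when $\dim M\geq8$, so we work with the following classes.

\begin{Def}
A nonempty smooth embedded hypersurface $\Sigma\subset M$ is \textbf{admissible} if $\Sing\Sigma=\overline\Sigma\setminus\Sigma$ has zero $(m-2)$-dimensional Hausdorff measure and $A(\Sigma\cap B(x,r))\leq Cr^m$ for some $C$ and all $x,r$.
\end{Def}

In this case $M\setminus\Sing\Sigma$ is simply connected. Hence $\overline\Sigma=\partial\Omega$ for an open set $\Omega$ lying locally on one side of $\Sigma$. Let $N$ be the outer unit normal, $S=\nabla N$ the shape operator and $h=\tr S$. We set
\[
q=|S|^2+D+4\delta,\qquad L=\Delta+q,\qquad Q(u)=\int_\Sigma|\nabla u|^2-qu^2 .
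\]
The \textbf{index} of $\Sigma$ is the index of $Q$ on Lipschitz functions with compact support in $\Sigma$.

\begin{Def}\label{Def:Ch}
For $h\in\R$, the class $\cC_h$ consists of the sets $\Omega$ as above such that $\Sigma$ has constant mean curvature $h$, and every point of $\partial\Omega$ which is nearest to some point of $M\setminus\partial\Omega$ belongs to $\Sigma$.
\end{Def}

Isoperimetric regions exist for every volume, and each of them belongs to some $\cC_h$. See \cite{Morgan} for regularity and \cite[Appendix C]{Gromov} for the condition on nearest points.

\subsection{Main Results}

\begin{Res}[The isoperimetric problem in projective planes]\label{Res:Planes}
Let $M$ be $\CC P^2$, $\HH P^2$ or $\OO P^2$. The isoperimetric regions of $M$ are exactly the geodesic balls of volume at most $V(M)/2$ and their complements. In particular
\[
I_M(v)=I_B\big(\min\{v,V(M)-v\}\big).
\]
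\end{Res}

For example, $V(\CC P^2)=\pi^2/2$, and $I_{\CC P^2}(t\pi^2/2)=2\pi^2t^{3/4}(1-\sqrt t)^{1/2}$ for $0<t\leq1/2$.

For $0\leq k\leq n-1$ put $a_k=d(k+1)-1$ and $b_k=d(n-k)-1$. The points at distance $r\in\,]0,\pi/2[$ from a projective subspace $\F P^k$ form a hypersurface of area proportional to $\cos^{a_k}r\,\sin^{b_k}r$. It is minimal when $\tan^2r=b_k/a_k$, and we then call it $T_k$. The hypersurfaces $T_k$ and $T_{n-1-k}$ are congruent, and $T_0$ is a geodesic sphere.

\begin{Res}[Minimal hypersurfaces of index one]\label{Res:Index}
An admissible minimal hypersurface of $\F P^n$ has index one if and only if its closure is congruent to one of the $T_k$.
\end{Res}

Let $\mathbf w(M)$ be the infimum of the areas of the closed embedded minimal hypersurfaces of $M$ with singular set of dimension at most $m-7$. By \cite{Zhou}, this is the Almgren--Pitts width of $M$.

\begin{CorRes}\label{Cor:Width}
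We have $\mathbf w(\F P^n)=A(T_k)$ with $k=\lfloor (n-1)/2\rfloor$. The constant $c=\mathbf w(\F P^n)/A(T_0)$ satisfies $\sqrt{e/\pi}\leq c\leq1$, and $c=1$ when $n=2$.
\end{CorRes}

\begin{Res}\label{Res:CMC}
Let $h\geq0$ and let $B_h\subset\F P^n$ be a geodesic ball whose boundary has mean curvature $h$. Every $\Omega\in\cC_h$ satisfies
\[
\Per(\Omega)-hV(\Omega)\geq c\,\big(\Per(B_h)-hV(B_h)\big).
\]
If $n=2$ and $h>0$, equality holds only if $\Omega$ is congruent to $B_h$.
\end{Res}

No stability or minimizing property of $\Omega$ is assumed in Theorem \ref{Res:CMC}.

\begin{CorRes}\label{Cor:Alln}
In every $\F P^n$ we have $\sqrt{e/\pi}\,I_B(v)\leq I_M(v)\leq I_B(v)$ for $0<v\leq V(M)/2$.
\end{CorRes}

\begin{Rem}
For $n\geq3$ the isoperimetric regions are expected to be tubes around subspaces $\F P^k$, with $k$ depending on the volume. We do not prove this. In those dimensions the sharp results of this paper are Theorem \ref{Res:Index} and the value of the width.
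\end{Rem}

Much is known about the profile as a function. Mu\~noz Flores and Nardulli \cite{FN} proved its local H\"older continuity in bounded geometry. The second order differential inequality of Bavard and Pansu \cite{BP} has since been extended to that setting by Antonelli, Pasqualetto, Pozzetta and Semola \cite{APPS}. The spaces in which the profile has actually been computed are few. Among them are $\R P^3$, by Ritor\'e and Ros \cite{RR}, and $\R P^n$, by Viana \cite{Viana}. Recent preprints treat the cubic flat three-torus \cite{Torus}, the space $\mathrm{Nil}_3$ \cite{EM} and the sub-Riemannian Heisenberg groups \cite{CKL}. The remaining projective spaces, beginning with $\CC P^2$, form a classical open case, discussed in Berger's book \cite[Section 7.1]{Berger}. They have no reflections in hypersurfaces, so symmetrization is not available, and the L\'evy--Gromov inequality is not sharp for them. Barbosa, do Carmo and Eschenburg \cite{BCE} studied the stability of geodesic spheres and tubes. Battaglia, Monti and Righini \cite{BMR} characterized stable geodesic spheres of $\CC P^n$ under an additional curvature bound. Small volumes are covered by perturbation arguments \cite{Nardulli}. To our knowledge, Theorems \ref{Res:Planes} and \ref{Res:Index} are new already for $\CC P^2$.

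The real analogue of Theorem \ref{Res:Index} is due to do Carmo, Ritor\'e and Ros \cite{CRR}. From them we take the idea of using test functions that are quadratic in the position and the normal, balanced by a linear map. The embedding of $M$ into Hermitian matrices was used for index estimates in \cite{ACS}. Over $\CC,\HH,\OO$ new curvature terms appear in the second variation, and two divergence identities give them the right sign. We also need an integral formula, Lemma \ref{Lem:Yano}. For $\F=\CC$ it is Yano's formula \cite{Yano} applied to the field $JN$, and its equality case is the one studied by Okumura \cite{Okumura}.

This formula yields a Bavard--Pansu inequality for $I_M$ which is an equality for balls of nonnegative mean curvature. That alone does not give Theorem \ref{Res:Planes}: the profile has a corner at half volume, and no boundary value is available there. We therefore take the mean curvature $h$ as the variable and replace the profile by the mountain pass level $\cW(h)$ of $\Per-hV$. This function satisfies a linear differential inequality on $]0,+\infty[$, and its value at $h=0$ is controlled by Theorem \ref{Res:Index}. The maximum principle then gives Theorem \ref{Res:CMC}. Parallel hypersurfaces are used to bound a min-max level as in \cite{MN,Zhou,BWo}. The existence theorems of min-max theory that we need are quoted as Theorems \ref{Thm:Zhou} and \ref{Thm:AC}.

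\subsection{Plan of the article}
\begin{enumerate}
\item Section \ref{Sec:Hyp} contains the formulas for hypersurfaces of $\F P^n$ and a sharp lower bound for $\int_\Sigma q$.
\item Section \ref{Sec:Index} proves Theorem \ref{Res:Index} and Corollary \ref{Cor:Width}.
\item Section \ref{Sec:Profile} proves Theorem \ref{Res:CMC}, and deduces Theorem \ref{Res:Planes} and Corollary \ref{Cor:Alln}.
\end{enumerate}

\section{Hypersurfaces of constant mean curvature in projective spaces}\label{Sec:Hyp}

\subsection{The model of Hermitian matrices}

We refer to \cite{FK} for the standard facts recalled here. Let $\cJ$ be the space of Hermitian matrices over $\F$ with indices $0,\dots,n$, endowed with
\[
X\circ Y=\tfrac12(XY+YX),\qquad \ip XY=\tfrac12\tr(X\circ Y).
\]
Multiplication by an element of $\cJ$ is a symmetric operator. We have, isometrically,
\[
M=\{p\in\cJ:\ p\circ p=p,\ \tr p=1\},\qquad T_pM=\{X\in\cJ:\ 2p\circ X=X\}.
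\]
Automorphisms of $(\cJ,\circ)$ preserve the trace and act transitively on the unit tangent bundle of $M$. Every element of $\cJ$ is mapped to a real diagonal matrix by an automorphism.

For a unit vector $N\in T_pM$ put
\[
p'=p_N=N\circ N-p,\qquad p''=\mathrm{Id}-p-p',\qquad \Psi=p'-p .
\]
After an automorphism, $p=E_{00}$, $N=E_{01}+E_{10}$ and $p'=E_{11}$, where the $E_{ij}$ are the elementary matrices. The geodesic with velocity $N$ is
\begin{equation}\label{Eq:Geod}
\exp_p(tN)=\cos^2t\;p+\sin t\cos t\;N+\sin^2t\;p' .
\end{equation}
Hence the second fundamental form of $M$ in $\cJ$ is $\II(X,Y)=2X\circ Y-4\ip XYp$.

The idempotents $p,p',p''$ determine the orthogonal Peirce decomposition
\[
\cJ=\R p\oplus\R p'\oplus\F N\oplus\cD\oplus\cD'\oplus\cJ''.
\]
In the normal form above, the last four summands consist of the matrices supported, up to transposition, in the entries $(0,1)$, $(0,j)$, $(1,j)$ and $(i,j)$ respectively, with $i,j\geq2$. We call $\F N$ the line of $N$ and write $\F N=\R N\oplus\cV$ orthogonally. Then
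\[
T_pM=\R N\oplus\cV\oplus\cD,\qquad T_{p'}M=\F N\oplus\cD',\qquad \dim\cV=\delta,\qquad\dim\cD=D .
\]
The following rules are read off the normal form. For $\OO$ one uses $u(\bar ux)=|u|^2x$.
\begin{itemize}
\item[(a)] For $U,U'\in\F N$ we have $U\circ U'=\ip U{U'}(p+p')$ and $U\circ\cJ''=0$.
\item[(b)] For $U\in\F N$, the operator $\gamma_UX=2U\circ X$ exchanges $\cD$ and $\cD'$, and $\gamma_U^2=|U|^2$ on $\cD\oplus\cD'$. In particular $\gamma_U\gamma_N=-\gamma_N\gamma_U$ there, if $U\in\cV$.
\item[(c)] For $X\in\cD$ we have $X\circ X\in|X|^2p+\cJ''$ and $2X\circ\gamma_NX=|X|^2N$. The sum of $X\circ X$ over an orthonormal basis of $\cD$ is $Dp+d\,p''$.
\end{itemize}

\subsection{Differential identities}

Let $\Sigma$ be a hypersurface of constant mean curvature $h$. We regard the position $p$, the normal $N$, and $p',p'',\Psi$ as $\cJ$-valued functions on $\Sigma$, and write $\partial$ for their derivative. Subscripts $\cV,\cD,\cD'$ denote components. With $U_1,\dots,U_\delta$ an orthonormal basis of $\cV$, define
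\[
\alpha=\sum_j\ip{SU_j}{U_j},\qquad \omega=\sum_j\gamma_{U_j}(SU_j)_\cD\in\cD',\qquad \hat\omega=\gamma_N\omega\in\cD,\qquad\zeta=\alpha p'+\omega .
\]
Note that $\hat\omega$ is a tangent vector field on $\Sigma$. By (b) and the Cauchy--Schwarz inequality,
\begin{equation}\label{Eq:CS}
\alpha^2+|\omega|^2\leq\delta\sum_j|SU_j|^2 .
\end{equation}
We also put $w=|S|^2-D$ and $q_*=2D+4\delta$, so that $q=w+q_*$. Finally, $\Pi$ is the $\cJ$-valued $1$-form on $\Sigma$ given by $\Pi(X)=X_\cV=2p'\circ X$.

\begin{Lemme}\label{Lem:Formulas}
There is a function $R$ with values in $\cJ''$ such that
\begin{align}
|\nabla\Psi|^2-q|\Psi|^2&=-\sum_j|SU_j|^2,\label{Eq:Psi}\\
\Delta p&=-hN-2mp+2\delta p'+2d\,p'',\label{Eq:Dp}\\
LN&=4\delta N-2h(p+p')+4\zeta+4R,\label{Eq:LN}\\
\dv\Pi&=2\delta\Psi-\alpha N-\hat\omega .\label{Eq:divPi}
\end{align}
\end{Lemme}

\begin{proof}
For $X$ tangent to $\Sigma$ we have $\partial_Xp=X$ and $\partial_XN=SX+2N\circ X$, where $2N\circ X=\gamma_NX_\cD$. Hence
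\[
\partial_Xp'=2N\circ\partial_XN-X=\gamma_N(SX)_\cD-X_\cV,\qquad \partial_X\Psi=\gamma_N(SX)_\cD-2X_\cV-X_\cD .
\]
Thus $|\nabla\Psi|^2=|S|^2-\sum_j|SU_j|^2+4\delta+D$. Since $|\Psi|=1$, this is \eqref{Eq:Psi}.

Let $X_i$ be an orthonormal frame of $\Sigma$ which is geodesic at the point considered. Formula \eqref{Eq:Dp} follows from $\Delta p=-hN+\sum_i\II(X_i,X_i)$, (a) and (c).

Splitting $S$ into blocks along $\cV\oplus\cD$ gives $\sum_iX_i\circ SX_i=hp+\zeta+R$ with $R\in\cJ''$. Now
\[
\Delta N=\sum_i\partial_{X_i}(SX_i)+2\sum_i\partial_{X_i}N\circ X_i+2N\circ\Delta p .
\]
The Codazzi equation gives $\dv S=0$, because $M$ is Einstein and $h$ is constant. So the three terms on the right are
\[
-|S|^2N+2(hp+\zeta+R)-4hp,\qquad 2(hp+\zeta+R)+DN,\qquad -2h(p+p')-2DN .
\]
Adding $qN$ to their sum gives \eqref{Eq:LN}.

Finally, $\dv\Pi=2\sum_i\partial_{X_i}p'\circ X_i+2p'\circ\Delta p$, and the last term is $-hN+4\delta p'$. Choose the frame adapted to $\cV\oplus\cD$ at the point, diagonalizing the $\cD$-block of $S$. By (c), the vectors in $\cD$ contribute $(h-\alpha)N$. By (a) and (b), those in $\cV$ contribute
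\[
\sum_j\gamma_{U_j}\gamma_N(SU_j)_\cD-2\delta(p+p')=-\hat\omega-2\delta(p+p').
\]
This proves \eqref{Eq:divPi}.
\end{proof}

A geodesic sphere of radius $r$ has $S=\lambda_0=\cot r$ on $\cD$ and $S=\mu_0=2\cot2r=\lambda_0-1/\lambda_0$ on $\cV$. Therefore it satisfies
\begin{equation}\label{Eq:Sphere}
h=m\lambda_0-\delta/\lambda_0,\qquad \omega=0,\qquad\alpha=\delta\mu_0,\qquad w=h\mu_0 .
\end{equation}

For unit vectors $X,Y\in T_pM$ put $\kappa(X,Y)=\tr(p_X\circ p_Y)$. The normal form shows that this is the squared length of the projection of $Y$ onto the line $\F X$. By (a), it depends only on the two lines. So $\kappa(X,Y)=0$ if and only if $\F X\perp\F Y$.

\begin{Lemme}\label{Lem:Yano}
Let $X_i$ be any orthonormal basis of principal directions, with principal curvatures $\lambda_i$. Then
\begin{equation}\label{Eq:Yano}
\dv\hat\omega=\delta w-h\alpha-\cY,\qquad\text{where}\quad\cY=\frac12\sum_{i,k}\kappa(X_i,X_k)(\lambda_i-\lambda_k)^2\geq0 .
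\end{equation}
\end{Lemme}

\begin{proof}
The tensor $\cB(X,Y,Z,W)=\ip{\II(X,Y)}{\II(Z,W)}$ is invariant under the geodesic symmetries of $M$, hence parallel. For unit vectors, $\cB(X,X,Y,Y)=2+2\kappa(X,Y)$. If they are orthogonal, $\cB(X,Y,X,Y)=1-\kappa(X,Y)$.

Extend the $X_i$ to a frame which is geodesic at the point. For $X$ tangent to $\Sigma$ we have $\II(N,X)=\gamma_NX_\cD\in\cD'$, and the $\cD'$-component of $\sum_i\II(X_i,SX_i)$ is $2\omega$. Thus
\[
2\ip{\hat\omega}X=\sum_{i,j}S_{ij}\,\cB(X_i,X_j,N,X).
\]
At the point, the covariant derivatives in $M$ of $X_i$ and $N$ along $X_k$ are $-S_{ki}N$ and $\lambda_kX_k$. Hence
\begin{align*}
2\dv\hat\omega={}&\sum_{i,j,k}(\nabla_kS_{ij})\,\cB(X_i,X_j,N,X_k)-2\sum_k\lambda_k^2\,\cB(N,X_k,N,X_k)\\
&+\sum_{i,k}\lambda_i\lambda_k\,\cB(X_i,X_i,X_k,X_k)-h\sum_i\lambda_i\,\cB(X_i,X_i,N,N).
\end{align*}
From $\cB(X,X,X,X)=4|X|^4$ we get $\cB(X,X,N,X)=0$ for $X\perp N$. So the totally symmetric part of $\nabla S$ does not contribute to the first sum. By the Codazzi equation, the rest of $\nabla S$ is determined by $N$ and the curvature tensor of $M$. As isometries act transitively on unit vectors, the first sum is a constant $2C$ depending only on $M$.

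Write $\kappa_{ik}=\kappa(X_i,X_k)$ and $\kappa_k=\kappa(N,X_k)$. Then $\sum_k\lambda_k\kappa_k=\alpha$ and $\sum_i\kappa_{ik}=d-\kappa_k$. We obtain
\[
\dv\hat\omega=C-|S|^2+\sum_k\kappa_k\lambda_k^2+\sum_{i,k}\kappa_{ik}\lambda_i\lambda_k-h\alpha=C+\delta|S|^2-\cY-h\alpha .
\]
On a geodesic sphere $\cY=0$, so \eqref{Eq:Sphere} gives $C=-\delta D$.
\end{proof}

\begin{Lemme}\label{Lem:Rigid}
Let $\Sigma$ be admissible, with constant mean curvature $h$ and $\cY\equiv0$. Let $\Sigma'$ be a component of $\Sigma$.
\begin{itemize}
\item[(i)] If $n=2$, then $\overline{\Sigma'}$ is a geodesic sphere. Moreover $S=\lambda$ on $\cD$ and $S=(h-D\lambda)/\delta$ on $\cV$, where $\lambda$ is one of the two roots of $m\lambda-\delta/\lambda=h$.
\item[(ii)] If $h=0$, then $\overline{\Sigma'}$ is congruent to some $T_k$.
\end{itemize}
\end{Lemme}

\begin{proof}
Let $X,Y$ be unit eigenvectors of $S$ with different eigenvalues. Since $\cY=0$, we have $\F X\perp\F Y$. Hence $\F X$ lies in the sum of $\R N$ and the eigenspace of $X$. If $X$ is not orthogonal to $\cV$, then $\kappa(X,N)>0$, so $\F X$ contains a vector $N+X'$ with $X'$ in that eigenspace. This cannot happen for both $X$ and $Y$, because $\ip{N+X'}{N+Y'}=1$. So $\cV$ lies in a single eigenspace, with eigenvalue $\mu$, say. Then $\omega\equiv0$, and \eqref{Eq:Yano} gives $w=h\mu$.

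Suppose $n=2$. Then $\cD$ is the line of any of its unit vectors, so $S=\lambda$ on $\cD$ for some function $\lambda$. The equation $w=h\mu$ reads $\lambda^2-\mu\lambda-1=0$. Thus $h=m\lambda-\delta/\lambda$, and $\lambda=\cot r$ is constant on $\Sigma'$, with $0<|r|<\pi/2$. By \eqref{Eq:Geod} and the formulas for $\partial p,\partial N,\partial p'$, the map $\exp_p(-rN)$ has zero differential. So $\Sigma'$ is an open subset of a geodesic sphere.

Suppose $h=0$ and $n\geq3$, so that $\F\neq\OO$. Now $|S|^2=D$. The preimage of $\Sigma'$ under the Hopf fibration is a minimal hypersurface of dimension $m+\delta$ in the unit sphere of $\F^{n+1}$. Its second fundamental form has squared norm $|S|^2+2\delta=m+\delta$; see \cite{Lawson2}. By the local theorem of Chern--do Carmo--Kobayashi and Lawson \cite{CCK,Lawson1}, it is an open subset of a minimal Clifford product of two spheres. The connected group of unit scalars preserves this product, by analyticity, and hence preserves each of the two linear factors. They are therefore $\F$-subspaces, and $\Sigma'$ is open in a copy of some $T_k$.

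In both cases $\Sigma'$ is open in a closed connected hypersurface $T$, and is closed in the connected set $T\setminus\Sing\Sigma$. Hence $\overline{\Sigma'}=T$.
\end{proof}

\subsection{Comparison with geodesic spheres}

\begin{Rem}\label{Rem:Cutoff}
On an admissible $\Sigma$ there are Lipschitz functions $0\leq\eta_i\leq1$ with compact support, such that $\eta_i\to1$ pointwise and $\int|\nabla\eta_i|^2\to0$. To get them, cover $\Sing\Sigma$ by finitely many balls with $\sum r_j^{m-2}$ small, and take the minimum of the usual cutoffs. Two facts follow, which we use without further mention. First, $\int_\Sigma\dv X=0$ if $X\in L^2$ and $\dv X\in L^1$. Second, if $|S|\in L^2$, then $Q$ has the same index on the space $\mathcal U$ of bounded locally Lipschitz functions with gradient in $L^2$. In that case $\mathcal U$ contains the locally constant bounded functions and the components of $p,N,p'$.
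\end{Rem}

By \eqref{Eq:Sphere}, geodesic balls are parametrized by their mean curvature $h\in\R$. Let $V_0(h)$, $A_0(h)$, $\mu_0(h)$ and $q_0(h)=q_*+h\mu_0(h)$ be the corresponding values of the volume, the perimeter, $\mu_0$ and $q$. The derivative of $h$ with respect to the radius is $-q_0$, so
\begin{equation}\label{Eq:ODE0}
V_0'=-A_0/q_0,\qquad A_0'=hV_0' .
\end{equation}

\begin{Lemme}\label{Lem:q}
If $\Sigma$ is admissible with constant mean curvature $h\geq0$, then $\int_\Sigma q\geq q_0(h)A(\Sigma)$. If $n=2$, $h>0$ and equality holds, the closure of each component is congruent to $\partial B_h$, with $N$ pointing out of the ball.
\end{Lemme}

\begin{proof}
We may assume $|S|\in L^2$. Let $\bar\mu$ and $\bar w$ be the mean values of $\alpha/\delta$ and $w$. We must show $\bar w\geq h\mu_0$. If $\bar\mu\geq\mu_0$, integration of \eqref{Eq:Yano} gives $\bar w\geq h\bar\mu\geq h\mu_0$.

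Suppose $\bar\mu<\mu_0$. We have $|S|^2\geq F(\alpha/\delta)$, where $F(\mu)=\delta\mu^2+(h-\delta\mu)^2/D$. The function $F$ is convex, and strictly decreasing for $\mu\leq h/m$. Also $\mu_0<h/m$, since $\mu_0<\lambda_0$. By Jensen's inequality, $\bar w\geq F(\bar\mu)-D>F(\mu_0)-D=h\mu_0$.

If $h>0$, equality forces $\cY\equiv0$ and $\bar\mu=\mu_0$. In Lemma \ref{Lem:Rigid}(i), the positive root is $\lambda_0$ and the negative root gives $\alpha/\delta>\mu_0$. So $\lambda=\lambda_0$ on every component.
\end{proof}

\begin{Lemme}\label{Lem:Balls}
The function $I_B$ has a unique maximum point, which is larger than $V(M)/2$. Moreover $I_B(v)<I_B(V(M)-v)$ for $0<v<V(M)/2$.
\end{Lemme}

\begin{proof}
The function $I_B$ is strictly concave, with derivative $h$. Solving \eqref{Eq:Sphere} for $\lambda_0$ gives
\[
\mu_0(h)+\mu_0(-h)=\Big(\frac1m-\frac1\delta\Big)\sqrt{h^2+4m\delta}<0 .
\]
So $q_0(h)<q_0(-h)$ for $h>0$. Since $(\log A_0)'=-h/q_0$, we get $A_0(h)<A_0(-h)$ for $h>0$. For $0<s<A_0(0)$, let $h_+(s)>0>h_-(s)$ solve $A_0=s$, and let $v_1(s)<v_2(s)$ be the corresponding volumes. Then $h_+<|h_-|$, and
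\[
v_1(s)-\big(V(M)-v_2(s)\big)=\int_0^s\Big(\frac1{h_+}-\frac1{|h_-|}\Big)
\]
is positive and increasing in $s$. Letting $s\to A_0(0)$ proves the first claim. For $v<V(M)/2$ take $s=I_B(v)$. Then $v_1(s)=v<V(M)-v<v_2(s)$, which proves the second.
\end{proof}

\section{Minimal hypersurfaces of index one}\label{Sec:Index}

In this section $\Sigma$ is admissible and $h=0$. We extend $Q$ and its bilinear form to $\F^{n+1}$-valued functions by summing over real components. The real inner product of $\F^{n+1}$ is denoted by a dot, and the standard basis by $\mathbf e_0,\dots,\mathbf e_n$.

\begin{Lemme}\label{Lem:IndexOne}
If $\Sigma$ has index one, then it is connected and $|S|\in L^2$. If $u\in\mathcal U$ and $\int qu=0$, then $Q(u)\geq0$. If moreover $Q(u)=0$, then $Q(u,v)=0$ for all $v\in\mathcal U$.
\end{Lemme}

\begin{proof}
Fix $u_0$ with compact support and $Q(u_0)<0$. The form $Q$ is nonnegative on the $Q$-orthogonal complement of $u_0$. Hence $Q(\eta_i)\geq Q(\eta_i,u_0)^2/Q(u_0)$ is bounded below, and Fatou's lemma gives $\int q<\infty$. The characteristic function of each component has $Q<0$, so there is only one component. Finally $Q(1)<0$ and $Q(u,1)=-\int qu$. The remaining claims follow from this and the Cauchy--Schwarz inequality on the $Q$-orthogonal complement of $1$.
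\end{proof}

Our test functions are $\Psi a-Nb$, where $a,b\in\R^{n+1}$ are constant \emph{real} vectors. Using real vectors allows us to treat the octonions together with the other two cases. Put
\[
\Theta=2\zeta\circ(\zeta\circ p')-(\zeta\circ\zeta)\circ p',\qquad\text{so that}\qquad\tr\Theta=\tr\big((\zeta\circ\zeta)\circ p'\big)=\alpha^2+|\omega|^2 .
\]

\begin{Lemme}\label{Lem:Pointwise}
For $a,b\in\R^{n+1}$ we have $a\cdot\Theta a\geq0$ and $\big((\zeta a)\cdot(p'b)\big)^2\leq(a\cdot\Theta a)\,|p'b|^2$.
\end{Lemme}

\begin{proof}
If $\F$ is associative, then $\Theta=\zeta p'\zeta$. So $a\cdot\Theta a=|p'\zeta a|^2$, while $(\zeta a)\cdot(p'b)=(p'\zeta a)\cdot(p'b)$.

Let $\F=\OO$. For distinct $i,j,k$, the equations $p'\circ p'=p'$ and $\tr p'=1$ give $p'_{ii}p'_{jk}=p'_{ji}p'_{ik}$. Some $p'_{ii}$ is nonzero, so the entries of $p'$ lie in a subalgebra generated by two elements, hence in a quaternion subalgebra $H$. The splitting $\OO=H\oplus H^\perp$ is a $\mathbb Z_2$-grading. Write $\zeta=\zeta_0+\zeta_1$ accordingly, and define $\Theta_i$ as $\Theta$, with $\zeta_i$ in place of $\zeta$. The entries of $\Theta-\Theta_0-\Theta_1$ lie in $H^\perp$. Therefore
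\[
(\zeta a)\cdot(p'b)=(\zeta_0a)\cdot(p'b),\qquad a\cdot\Theta a=a\cdot\Theta_0a+a\cdot\Theta_1a .
\]
The matrix $\Theta_1$ is the image of $p'$ under the quadratic representation of $\zeta_1$, which preserves the cone of squares \cite[Chapter III]{FK}. So $\Theta_1=X\circ X$ for some $X\in\cJ$, and $a\cdot\Theta_1a=|Xa|^2\geq0$. The claim now follows from the associative case applied to $\zeta_0$.
\end{proof}

\begin{Lemme}\label{Lem:Energy}
Assume $|S|\in L^2$. Then $\int qN=q_*\int N$, and for $a,b\in\R^{n+1}$
\begin{align}
Q(Nb)&=-8\delta\int_\Sigma|p'b|^2,\label{Eq:QN}\\
Q(pa,Nb)&=-2\delta\int_\Sigma a\cdot Nb,\label{Eq:QpN}\\
Q(\Psi a-Nb)&\leq Q(\Psi a)+\frac2\delta\int_\Sigma a\cdot\Theta a .\label{Eq:Qmain}
\end{align}
\end{Lemme}

\begin{proof}
By Lemma \ref{Lem:Formulas},
\begin{equation}\label{Eq:Lmin}
Lp=(w+2\delta)p+2\delta p'+2d\,p'',\qquad LN=4\delta N+4\zeta+4R .
\end{equation}
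So $N\circ Lp-p\circ LN=wN/2$. The left side has integral zero, which proves $\int qN=q_*\int N$. Next, by \eqref{Eq:divPi},
\[
N\circ LN=4\delta(p+p')+2\alpha N+2\hat\omega=8\delta p'-2\dv\Pi .
\]
Since $Q(Nb)=-\int b\cdot(N\circ LN)b$ and $b\cdot p'b=|p'b|^2$, we obtain \eqref{Eq:QN}.

For the mixed terms, let $k=ba^T-ab^T$ and $KX=kX-Xk$. Expanding in entries gives, for $X,Y\in\cJ$,
\begin{equation}\label{Eq:Pairing}
(Xa)\cdot(Yb)=a\cdot(X\circ Y)b+\tfrac12\ip{KX}Y .
\end{equation}
The operator $K$ is a skew-symmetric derivation of $\cJ$, since it generates conjugation by real rotations. Thus $p\mapsto Kp$ is a Killing field of $M$, and the divergence theorem in $\Omega$ gives
\begin{equation}\label{Eq:Flux}
\int_\Sigma\ip{Kp}N=0 .
\end{equation}
Also $\ip{K(N\circ N)}N=2\ip{KN}{N\circ N}=-2\ip{K(N\circ N)}N$, so this quantity vanishes. As $\Psi=N\circ N-2p$, it follows that $\ip{K\Psi}N=-2\ip{Kp}N$.

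We claim that
\begin{equation}\label{Eq:Flux2}
\int_\Sigma\ip{Kp'}\omega=0 .
\end{equation}
Let $\xi=(Kp')_{\cD'}$. For $U\in\F N$, applying $K$ to $U=2p'\circ U$ gives $(KU)_\cD=\gamma_U\xi$. Consider the $1$-form $\theta=\ip{KN}\Pi$. Since $\partial_{U_j}N=SU_j$,
\[
\dv\theta=-\sum_j\ip{SU_j}{KU_j}+\ip{KN}{2\delta\Psi-\alpha N-\hat\omega}.
\]
The $\cV$-block of $S$ is symmetric and does not contribute to the sum. The sum therefore equals $\sum_j\ip{(SU_j)_\cD}{\gamma_{U_j}\xi}=\ip\omega\xi$. Moreover $\ip{KN}{\hat\omega}=\ip{\gamma_N\xi}{\gamma_N\omega}=\ip\xi\omega$. Hence $\dv\theta=-2\ip{Kp'}\omega+4\delta\ip{Kp}N$, and \eqref{Eq:Flux2} follows from \eqref{Eq:Flux}.

We now apply \eqref{Eq:Pairing}, recalling that $Kp\in T_pM$ and $Kp'\in T_{p'}M$. The products $(pa)\cdot(\zeta b)$, $(pa)\cdot(Rb)$ and $(p'a)\cdot(Rb)$ vanish, and
\begin{gather*}
(pa)\cdot(Nb)=\tfrac12a\cdot Nb+\tfrac12\ip{Kp}N,\qquad(\Psi a)\cdot(Nb)=-\ip{Kp}N,\\
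(p'a)\cdot(\zeta b)-(\zeta a)\cdot(p'b)=\ip{Kp'}\omega .
\end{gather*}
Together with \eqref{Eq:Lmin}, \eqref{Eq:Flux} and \eqref{Eq:Flux2}, these give \eqref{Eq:QpN} and $Q(\Psi a,Nb)=-4\int(\zeta a)\cdot(p'b)$. Therefore
\[
Q(\Psi a-Nb)=Q(\Psi a)+8\int_\Sigma\Big((\zeta a)\cdot(p'b)-\delta|p'b|^2\Big).
\]
Lemma \ref{Lem:Pointwise} and the inequality $xy-\delta y^2\leq x^2/(4\delta)$ give \eqref{Eq:Qmain}.
\end{proof}

To balance the test functions we need \eqref{Eq:QN} to be strictly negative. It vanishes for certain singular cones, which the next lemma excludes.

\begin{Lemme}\label{Lem:Cone}
If $|S|\in L^2$ and $p'\mathbf e_j\equiv0$ for some $j$, then $\Sigma$ has index at least two.
\end{Lemme}

\begin{proof}
We have $p'\circ E_{jj}=0$, so $E_{jj}$ is orthogonal to $p'$ and to $\F N$. Thus the $(j,j)$ entries of $p'$, $N$ and $\Pi$ vanish identically. Let $\rho=p_{jj}$, which is the squared cosine of the distance to $E_{jj}$. Its normal derivative is $N_{jj}=0$. From this, \eqref{Eq:Dp} and \eqref{Eq:divPi},
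\[
|\nabla\rho|^2=4\rho(1-\rho),\qquad\Delta\rho=2d-2(m+d)\rho,\qquad\ip{\hat\omega}{\nabla\rho}=\hat\omega_{jj}=-2\delta\rho .
\]
So the mean value of $\rho$ is $\bar\rho=d/(m+d)$. If $\sigma^2$ is its variance, the mean value of $|\nabla\rho|^2$ equals both $2(m+d)\sigma^2$ and $4\bar\rho(1-\bar\rho)-4\sigma^2$. Hence $\sigma^2=2\bar\rho(1-\bar\rho)/(m+d+2)$.

Let $u=x+y(\rho-\bar\rho)$ with $x,y\in\R$. Multiplying \eqref{Eq:Yano} by $u^2$ and integrating gives $\int wu^2\geq4y\int\rho u$. Since $q_*=2(m+d)-2$,
\[
\frac{Q(u)}{A(\Sigma)}\leq-q_*x^2-4\bar\rho\,xy-2\sigma^2y^2 .
\]
The right side is negative definite if $q_*\sigma^2>2\bar\rho^2$, that is, if $2m(m+d-1)>d(m+d+2)$. This holds because $m>d$ and $m+d\geq4$.
\end{proof}

We shall use the following result of Zhou \cite[Theorem 1.1]{Zhou}, which holds in every dimension under positive Ricci curvature. The nonorientable alternative in his statement does not occur here, since $M$ is simply connected.

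\begin{Thm}[\cite{Zhou}]\label{Thm:Zhou}
The infimum $\mathbf w(M)$ is attained by a stationary embedded minimal hypersurface of index one, whose singular set has dimension at most $m-7$.
\end{Thm}

Such a hypersurface is admissible, by the monotonicity formula.

\begin{proof}[Proof of Theorem \ref{Res:Index}]
Let $\Sigma$ have index one, and put $Y=\int qN$ and $Z=\int q\Psi$. Note that $\tr Z=0$. After an automorphism, $Y$ is diagonal with entries $y_0,\dots,y_n$. If $y_j=0$, then $Q(N\mathbf e_j)\geq0$ by Lemma \ref{Lem:IndexOne}. Then \eqref{Eq:QN} gives $p'\mathbf e_j\equiv0$, contradicting Lemma \ref{Lem:Cone}. So all the $y_j$ are nonzero.

Fix $j$. We claim that there are an automorphism $g_j$ fixing $E_{jj}$ and a real vector $b^j$ with
\begin{equation}\label{Eq:Balance}
(g_jY)\,b^j=(g_jZ)\,\mathbf e_j .
\end{equation}
Let $Y'=Y-y_jE_{jj}$, and let $Z'$ be the component of $Z$ in $T_{E_{jj}}M$. Let $X\in T_{E_{jj}}M$ have entries $X_{ij}=Z_{ij}/y_i$ for $i\neq j$, so that $2Y'\circ X=Z'$. The stabilizer of $E_{jj}$ is transitive on unit tangent vectors, so it contains $g_j$ such that $g_jX$ is a real matrix. The matrix $g_jY'$ still has zero $j$-th row and column, and $2g_jY'\circ g_jX=g_jZ'$. The $j$-th column of this equation shows that $b^j=(g_jX)\mathbf e_j+(Z_{jj}/y_j)\mathbf e_j$ satisfies \eqref{Eq:Balance}.

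Set $\phi_j=(g_j\Psi)\mathbf e_j-(g_jN)b^j$. By \eqref{Eq:Balance}, $\int q\phi_j=0$, so every real component of $\phi_j$ has $Q\geq0$. We apply \eqref{Eq:Qmain} to the hypersurface $g_j\Sigma$. As $g_j$ preserves Jordan products and $(j,j)$ entries, the right side is the same as for $\Sigma$:
\[
Q(\phi_j)\leq Q(\Psi\mathbf e_j)+\frac2\delta\int_\Sigma\Theta_{jj}.
\]
For $X\in\cJ$ we have $\sum_j|X\mathbf e_j|^2=2|X|^2$. Summing over $j$ and using \eqref{Eq:Psi} and \eqref{Eq:CS},
\[
\sum_jQ(\phi_j)\leq-2\int_\Sigma\sum_i|SU_i|^2+\frac2\delta\int_\Sigma\big(\alpha^2+|\omega|^2\big)\leq0 .
\]
So all components of all the $\phi_j$ have $Q=0$. By Lemma \ref{Lem:IndexOne}, they are $Q$-orthogonal to $\mathcal U$.

We pair $\phi_j$ with $(g_jp)\mathbf e_j$. By Lemma \ref{Lem:Energy} and \eqref{Eq:Balance},
\[
0=Q\big(\phi_j,(g_jp)\mathbf e_j\big)=Q(\Psi\mathbf e_j,p\,\mathbf e_j)+\frac{2\delta}{q_*}\,\mathbf e_j\cdot(g_jY)b^j=Q(\Psi\mathbf e_j,p\,\mathbf e_j)+\frac{2\delta}{q_*}Z_{jj}.
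\]
Summing over $j$ and using \eqref{Eq:Lmin}, we get $0=-\int\tr(\Psi\circ Lp)=\int w$. Integration of \eqref{Eq:Yano} now gives $\cY\equiv0$. By Lemma \ref{Lem:Rigid}, $\overline\Sigma$ is congruent to some $T_k$.

Conversely, let $\F\neq\OO$ and $\ell=a_k+b_k=m+\delta$. On $T_k$ we have $q=2\ell$. Eigenfunctions of the Laplacian of $T_k$ lift to even eigenfunctions on the minimal Clifford hypersurface $S^{a_k}\times S^{b_k}$. The spectrum of the latter consists of the numbers
\[
\ell\Big(\frac{i(i+a_k-1)}{a_k}+\frac{j(j+b_k-1)}{b_k}\Big),\qquad i,j\geq0,
\]
and even functions have $i+j$ even. Among these, only $i=j=0$ gives a value below $2\ell$. So $T_k$ has index one. In $\OO P^2$ the two $T_k$ are congruent, and they have index one by Theorem \ref{Thm:Zhou} and the first part of the proof. By Remark \ref{Rem:Cutoff}, removing $\Sing\Sigma$ from $T_k$ does not change the index.
\end{proof}

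\begin{proof}[Proof of Corollary \ref{Cor:Width}]
By Theorems \ref{Thm:Zhou} and \ref{Res:Index}, $\mathbf w(M)=\min_kA(T_k)$. The areas of the tubes around $\F P^k$ have integral $V(M)$ over $]0,\pi/2[$, and $a_k+b_k$ does not depend on $k$. Hence
\[
A(T_k)=C_M\,\Lambda(a_k)\Lambda(b_k),\qquad\Lambda(t)=\frac{(t/2e)^{t/2}}{\Gamma(\frac{t+1}2)},
\]
with $C_M$ independent of $k$. We have
\[
(\log\Lambda)''(t)=\frac1{2t}-\sum_{j\geq0}\frac1{(t+2j+1)^2}>\frac1{2t}-\sum_{j\geq0}\frac1{(t+2j)(t+2j+2)}=0 .
\]
So $A(T_k)$ is least when $|a_k-b_k|$ is least, that is, for $k=\lfloor(n-1)/2\rfloor$. For $n=2$ this is $k=0$. By Stirling's formula $\Lambda\to1/\sqrt{2\pi}$ at infinity, so the log-convex function $\Lambda$ is decreasing. Since $b_k\leq b_0$ and $a_0\geq1$, we conclude that $c\geq\Lambda(\infty)/\Lambda(1)=\sqrt{e/\pi}$.
\end{proof}

\section{The mountain pass level and the isoperimetric profile}\label{Sec:Profile}

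For a $1$-Lipschitz function $f$ on $M$ let $V_f(t)=V(\{f<t\})$. For $h\geq0$ define
\[
\cW(h)=\inf_f\ \esssup_{t\in\R}\big(V_f'(t)-hV_f(t)\big),
\]
where $f$ runs over the $1$-Lipschitz functions for which $V_f$ is Lipschitz. The function $\cW$ is $V(M)$-Lipschitz. It is nonnegative, because $V_f(t)=0$ for $t<\min f$.

Our first lemma is an upper barrier for $\cW$, obtained from the Heintze--Karcher argument \cite{HK}.

\begin{Lemme}\label{Lem:Barrier}
Let $h\geq0$ and $\Omega\in\cC_h$, with perimeter $P$ and volume $v$. Then $\cW(h)\leq P-hv$. If $h>0$ and $0<\tau<\int_\Sigma q$, then for all sufficiently small $|s|$
\[
\cW(h+s)\leq P-(h+s)v+\frac{P^2}{2\tau}s^2 .
\]
\end{Lemme}

\begin{proof}
Let $f$ be the signed distance to $\partial\Omega$, negative in $\Omega$. For $x\in\Sigma$, let $I_x\ni0$ be the largest open interval on which $f(\exp_x(tN))=t$. Let $J(x,t)$ be the Jacobian of the normal exponential map for $t\in I_x$, and zero otherwise. By Definition \ref{Def:Ch}, this map is injective on $\{t\in I_x\}$ with image of full measure. So
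\[
V_f(t)=v+\int_0^t\!\!\int_\Sigma J(x,t')\,dA\,dt' .
\]
On $I_x$ we have $\partial_tJ=h_tJ$, where $h_0=h$. By the Riccati equation and $\mathrm{Ric}>0$, the function $h_t$ is decreasing in $t$, with derivative $-q(x)$ at $t=0$. In particular $J\leq e^{ht}$. Hence $V_f$ is Lipschitz, and $V_f(t)=v+Pt+o(t)$ by dominated convergence.

The function $G(x,t)=1-J(x,t)+h\int_0^tJ(x,t')\,dt'$ vanishes at $t=0$. It is nondecreasing as $t$ moves away from $0$ in either direction, also across the endpoints of $I_x$. Moreover $G(x,t)=q(x)t^2/2+o(t^2)$ for each $x$. So $\Phi(t)=\int_\Sigma G\,dA$ has the same monotonicity, and Fatou's lemma gives $\liminf_{t\to0}\Phi(t)/t^2\geq\frac12\int_\Sigma q$. For almost every $t$,
\[
V_f'(t)-(h+s)V_f(t)=P-(h+s)v-\Phi(t)-s\big(V_f(t)-v\big).
\]
Taking $s=0$ proves the first claim.

Choose $\tau'<\int q$ and $P'>P$ with $0<P'^2/\tau'\leq P^2/\tau$. Choose $t_0>0$ such that $\Phi(t)\geq\tau't^2/2$ and $|V_f(t)-v|\leq P'|t|$ for $|t|\leq t_0$. For these $t$, the sum of the last two terms above is at most $P'^2s^2/(2\tau')$. For $|t|\geq t_0$ it is at most $-\tau't_0^2/2+|s|V(M)$, which is negative for small $|s|$.
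\end{proof}

To show that $\cW(h)$ is attained we use Allen--Cahn min-max theory. Let $F$ be a standard double-well potential, with nondegenerate zeros at $\pm1$, and let $\sigma_F=\int_{-1}^1\sqrt{2F}$. On $W^{1,2}(M)$ consider
\[
\mathcal E_{\varepsilon,h}(u)=\frac1{\sigma_F}\int_M\Big(\frac\varepsilon2|\nabla u|^2+\frac{F(u)}\varepsilon\Big)-h\int_M\frac{1+u}2 .
\]
For small $\varepsilon$ this functional has two constant local minimizers $u_\pm=\pm1+O(\varepsilon)$. Let $\beta_\varepsilon(h)$ be the infimum, over continuous paths from $u_-$ to $u_+$, of the maximum of $\mathcal E_{\varepsilon,h}$ along the path. Up to normalization, the following is proved in the cited papers for closed manifolds of any dimension at least three with $\mathrm{Ric}>0$.

\begin{Thm}\label{Thm:AC}
For each $h\geq0$ there is a sequence $\varepsilon_i\to0$ with the following properties.
\begin{itemize}
\item[(i)] {\rm(Guaraco \cite{Guaraco})} If $h=0$, then $\beta_{\varepsilon_i}(0)$ converges to the mass of a nonzero stationary integral varifold. Its support is an embedded minimal hypersurface with singular set of dimension at most $m-7$.
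\item[(ii)] {\rm(Bellettini--Wickramasekera \cite{BWi}, Bellettini--Workman \cite{BWo})} If $h>0$, then $\beta_{\varepsilon_i}(h)$ converges to $\Per(\Omega_h)-hV(\Omega_h)$ for some $\Omega_h\in\cC_h$.
\end{itemize}
\end{Thm}

\begin{Rem}
In (ii), the limit interface is constructed in \cite{BWi}. It has bounded first variation and a singular set of dimension at most $m-7$. The main theorem of \cite{BWo} says that, when $\mathrm{Ric}>0$, it has no minimal part and no self-touching points. So it is the multiplicity one embedded boundary of $\Omega_h$. The condition on nearest points is also part of the analysis of the distance function in \cite{BWo}. At such a point the tangent cones lie in a half-space, hence are hyperplanes, and the sheeting theorem applies.
\end{Rem}

\begin{Lemme}\label{Lem:Attained}
We have $\cW(0)\geq\mathbf w(M)$, and $\cW(h)=\Per(\Omega_h)-hV(\Omega_h)$ for $h>0$.
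\end{Lemme}

\begin{proof}
By Theorem \ref{Thm:AC} and Lemma \ref{Lem:Barrier}, it suffices to show $\limsup_{\varepsilon\to0}\beta_\varepsilon(h)\leq\cW(h)$. Let $f$ be a competitor with $V_f'\leq C+hV_f$ almost everywhere; then $C\geq0$. Truncating the one-dimensional heteroclinic solution gives smooth functions $\chi_\varepsilon:\R\to[-1,1]$ such that $\chi_\varepsilon(t)=\pm1$ for $\pm t\geq\sqrt\varepsilon$ and
\[
\int_\R\Big(\frac\varepsilon2\chi_\varepsilon'^2+\frac{F(\chi_\varepsilon)}\varepsilon\Big)\longrightarrow\sigma_F .
\]
The path $u_t=\chi_\varepsilon(t-f)$ joins $-1$ to $1$. Since $|\nabla f|\leq1$ and $V_f$ is Lipschitz, we have uniformly in $t$
\[
\mathcal E_{\varepsilon,h}(u_t)\leq(1+o(1))\big(C+hV_f(t+\sqrt\varepsilon)\big)-hV_f(t-\sqrt\varepsilon)=C+o(1).
\]
We join $\pm1$ to $u_\pm$ through constants, along which $\mathcal E_{\varepsilon,h}\leq O(\varepsilon)$. Thus $\beta_\varepsilon(h)\leq C+o(1)$.
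\end{proof}

\begin{proof}[Proof of Theorem \ref{Res:CMC}]
Let $\cW_0(h)=A_0(h)-hV_0(h)$. By \eqref{Eq:ODE0},
\[
\cW_0'=-V_0,\qquad\cW_0''=A_0/q_0 .
\]
Also $\cW_0(0)=A(T_0)$, and $\cW_0(h)\to0$ as $h\to+\infty$. By Lemma \ref{Lem:Barrier}, the inequality of the theorem follows once we show $\cW\geq c\,\cW_0$ on $[0,+\infty[$.

Suppose this fails. By Lemma \ref{Lem:Attained}, $\cW(0)\geq c\,\cW_0(0)$. Since $\cW\geq0$, the continuous function $\cW-c\,\cW_0$ attains a negative minimum at some $h\in\,]0,+\infty[$. Let $P$ and $v$ be the perimeter and volume of $\Omega_h$, so that $\cW(h)=P-hv$. By Lemma \ref{Lem:q}, we may apply Lemma \ref{Lem:Barrier} with any positive $\tau<q_0(h)P$. For small $|s|$ we get
\[
c\big(\cW_0(h+s)-\cW_0(h)\big)\leq\cW(h+s)-\cW(h)\leq-vs+\frac{P^2}{2\tau}s^2 .
\]
The first order terms give $v=cV_0(h)$. The second order terms give $cA_0(h)/q_0(h)\leq P^2/\tau$. Letting $\tau\to q_0(h)P$, we find $P\geq cA_0(h)$. Then $\cW(h)=P-hv\geq c\,\cW_0(h)$, a contradiction.

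Now let $n=2$, so that $c=1$. Let $h>0$, and let $\Omega\in\cC_h$ have perimeter $P$ and volume $v$ with $P-hv=\cW_0(h)$. For $0<\tau<\int_\Sigma q$ and small $|s|$,
\[
\cW_0(h+s)\leq\cW(h+s)\leq\cW_0(h)-vs+\frac{P^2}{2\tau}s^2 .
\]
Hence $v=V_0(h)$, so $P=A_0(h)$, and the second order terms give $\tau\leq q_0(h)P$. Thus equality holds in Lemma \ref{Lem:q}. Each component of $\Sigma$ then has area $A_0(h)=P$. So there is only one, and $\Omega$ is congruent to $B_h$.
\end{proof}

Since $I_B$ is concave with derivative $h$ at $V_0(h)$, we have
\begin{equation}\label{Eq:Legendre}
\cW_0(h)+hv\geq I_B(v)\qquad\text{for all }h\geq0\text{ and }v\in\,]0,V(M)[ .
\end{equation}

\begin{proof}[Proof of Theorem \ref{Res:Planes}]
Let $\Omega$ be an isoperimetric region. Its complement is one as well, so we may assume $\Omega\in\cC_h$ with $h\geq0$. Let $v=V(\Omega)$. By Theorem \ref{Res:CMC} with $c=1$, and by \eqref{Eq:Legendre},
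\[
\Per(\Omega)\geq\cW_0(h)+hv\geq I_B(v)\geq\Per(\Omega).
\]
So equality holds throughout. Comparison with the complement of a ball gives $I_B(v)\leq I_B(V(M)-v)$. Hence $v\leq V(M)/2$ by Lemma \ref{Lem:Balls}. If $h=0$, then $I_B(v)=\cW_0(0)=\max I_B$, which the same lemma excludes. So $h>0$, and $\Omega$ is a geodesic ball by the equality case of Theorem \ref{Res:CMC}.

We have shown that every isoperimetric region is a ball of volume at most $V(M)/2$ or the complement of one. Isoperimetric regions exist for every volume, and balls of equal volume are congruent. Therefore all these sets are isoperimetric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Alln}]
The upper bound is clear. Let $v\leq V(M)/2$. An isoperimetric region of volume $v$, or its complement, belongs to $\cC_h$ with $h\geq0$. Let $v'\in\{v,V(M)-v\}$ be the volume of that set. By Theorem \ref{Res:CMC}, the inequality $c\leq1$, \eqref{Eq:Legendre} and Lemma \ref{Lem:Balls},
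\[
I_M(v)\geq c\,\cW_0(h)+hv'\geq c\,I_B(v')\geq c\,I_B(v).
\]
Corollary \ref{Cor:Width} gives $c\geq\sqrt{e/\pi}$.
\end{proof}

\end{document}
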